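# A variety of general type that fibres over the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Popa and Schnell proved that every holomorphic one-form on a smooth projective variety of general type has a zero. Corrêa, Kollár, Schreieder and Wang asked whether such a variety can nevertheless carry a closed real one-form without zeros, or equivalently fibre smoothly over the circle. We show that it can, in every complex dimension $n\ge 8$. We also show that for every $n\ge4$ the canonical volume of a smooth projective $n$-fold is not bounded in terms of its Betti numbers, in contrast with the theorem of Cascini and Tasin for threefolds.

## 1. Introduction

Varieties are complex, and their dimensions are complex dimensions. For a smooth projective variety $X$, consider two conditions.

* **(A)** $X$ carries a holomorphic one-form without zeros.
* **(B)** $X$ carries a closed real one-form without zeros. By Tischler [Ti], this means that $X$ is a $C^\infty$ fibre bundle over $S^1$.

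### Previous results

Clearly (A) implies (B), and Kotschick [Kot] asked about the converse. It holds for surfaces (Schreieder [Sch]) and for threefolds (Hao–Schreieder [HS]). Popa and Schnell [PS] proved that a variety of general type never satisfies (A). Hence no variety of general type of dimension at most three fibres over the circle.

In 2026, Corrêa, Kollár, Schreieder and Wang [CKSW] showed that (B) does not imply (A) in general. They left open whether the Popa–Schnell theorem has a topological counterpart:

> **[CKSW, Question 28].** Can a smooth complex projective variety of general type admit a real closed one-form without zeros? Equivalently, can its underlying differentiable manifold fiber smoothly over $S^1$?

A related problem concerns the canonical volume $\operatorname{vol}(X)=\lim n!\,h^0(mK_X)/m^n$. For curves and surfaces it is classically bounded in terms of the Betti numbers. Cascini and Tasin [CT] proved such a bound for smooth threefolds. To my knowledge, the question was open for smooth varieties in every dimension $n\geq4$.

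### New results

**Theorem A.** *For every $n\ge8$ there is a smooth projective $n$-fold of general type that is a $C^\infty$ fibre bundle over $S^1$. For $n=8$ there is one with fundamental group $\mathbb Z^{14}$.*

This answers the question above. It also shows that the implication (B) ⇒ (A) fails for varieties of general type.

**Theorem B.**

1. *For every $n\ge4$ there is a sequence of smooth projective $n$-folds of general type with identical Betti and Hodge numbers and with volumes tending to infinity.*
2. *For every $n\ge8$ there is such a sequence for which, in addition, the Betti numbers over all fields are bounded by a single constant.*

By [CT], the range of dimensions in part 1 is optimal.

### Method

The strategy resembles that of Răsdeaconu and Şuvaina [RS], who build on Catanese and LeBrun [CL]. They produce varieties of general type with unexpected smooth topology in two steps. First they verify positivity of the canonical class on a model with quotient singularities. Then they take products, so that the h-cobordism theorem turns homotopy information into a diffeomorphism.

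Our proof has two similar steps, with a resolution in place of their smoothing and Farrell's fibring theorem in place of Smale's theorem.

The new ingredient is a pair of smooth fourfolds of general type, $X_2$ and $X_3$. The cohomology of $X_p$ with coefficients in a suitably generic rank-one local system vanishes in every characteristic other than $p$. The product $X_2\times X_3$ therefore has this property in every characteristic.

Two ideas are borrowed. Quotients of products of curves with $\chi(\omega)=0$ go back to Ein and Lazarsfeld [EL], and were developed in [CDJ] and [DJL]. The singular model of $X_3$ is a quotient of this kind; what we need in addition is a resolution that contributes no twisted cohomology. Taking a product to cancel coprime torsion is the device of Gorchinskiy and Orlov [GO].

## 2. Preliminaries

Fix an elliptic curve $E$. A *variety over $E^r$* is a projective variety $Y$ with a morphism $a\colon Y\to E^r$. Its automorphisms $g$ are always required to satisfy $a\circ g=a$. An *axis* in $Y$ is a curve that $a$ maps isomorphically onto a translate of one of the $r$ coordinate factors.

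Let $k$ be a field. A rank-one local system $L=L_1\boxtimes\dots\boxtimes L_r$ of $k$-vector spaces on $E^r$ is called *full* if every $L_j$ is nontrivial. We use the same letter for its pullbacks. Automorphisms of $Y$ act canonically on $H^*(Y,L)$.

We use the Künneth formula and the following standard facts.

**(2.1)** A nontrivial rank-one local system on $E$ has zero cohomology. Hence a full local system has zero cohomology on an axis, and on any projective bundle over an axis. A nontrivial rank-one local system on $\mathbb C^*$ has zero compactly supported cohomology.

**(2.2)** If a finite group $G$ acts on $Y$ and $|G|$ is invertible in $k$, then $H^*(Y/G,L)=H^*(Y,L)^G$.

**(2.3)** If $Y$ is smooth and $Z\subset Y$ is smooth of codimension $c$, then
$$H^*(\operatorname{Bl}_ZY,L)\cong H^*(Y,L)\oplus\bigoplus_{i=1}^{c-1}H^{*-2i}(Z,L).$$
This is equivariant for automorphisms that preserve $Z$.

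**(2.4)** Let $g$ be an automorphism of prime order of a smooth variety. Suppose it acts by a scalar on the normal bundle of each component of its fixed locus. After blowing up the fixed locus, the new fixed locus is a divisor, so the quotient by $g$ is smooth.

### The curves $C_2$ and $C_3$

Let $p\in\{2,3\}$ and $\zeta=e^{2\pi i/p}$. Choose a line bundle $M$ of degree one on $E$ and a section $s$ of $M^p$ with simple zeros. Let $C_p\to E$ be the cyclic cover $y^p=s$, and let $\sigma$ be its automorphism $y\mapsto\zeta y$.

Then $\sigma$ has $p$ fixed points and acts by $\zeta$ on the tangent line at each of them. Also $\deg K_{C_p}=p(p-1)>0$. By (2.1) and (2.2),
$$H^*(C_p,L_j)^\sigma=0\qquad\text{if $L_j$ is nontrivial and }\operatorname{char}k\ne p.\tag{2.5}$$

### Quoted theorems

**Reid–Tai criterion** [Re]. Let a finite group act on a smooth variety, freely in codimension one. Write the eigenvalues of an element at a fixed point as $e^{2\pi i a_j}$ with $0\le a_j<1$. If $\sum a_j\ge1$ for every nontrivial element at every fixed point, then the quotient has canonical singularities.

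**Kollár** [Kol, Theorem 7.8]. A resolution of a variety with quotient singularities induces an isomorphism on fundamental groups.

**Wall** [Wa]. Let $N$ be a connected finite-dimensional CW complex. Suppose that $\pi_1N$ is finitely presented, that $\mathbb Z[\pi_1N]$ is Noetherian, and that the homology of the universal cover is finitely generated over this ring. Then $N$ is dominated by a finite complex.

**Farrell** [Fa], in the form given by Siebenmann [Si]. Let $N$ be a closed connected smooth manifold of real dimension at least six, and let $\xi\colon\pi_1N\to\mathbb Z$ be surjective. Suppose that the associated infinite cyclic cover is dominated by a finite complex and that $\operatorname{Wh}(\pi_1N)=0$. Then $\xi$ is induced by a smooth fibre bundle $N\to S^1$.

**Bass–Heller–Swan** [BHS]. $\operatorname{Wh}(\mathbb Z^m)=0$ for every $m$.

## 3. From a threefold to an acyclic fourfold

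**Proposition 3.1.** *Let $p\in\{2,3\}$. Let $T$ be a smooth threefold over $E^r$ with an automorphism $h$ of order $p$ such that:*

* **(a)** *the fixed locus $T^h$ is a disjoint union of axes, and $h$ has eigenvalues $\zeta,\zeta^{-1}$ on their normal bundles;*
* **(b)** *$h$ acts trivially on $H^*(T,L)$ for every full $L$ over every field of characteristic different from $p$.*

*Then $(T\times C_p)/\langle(h,\sigma)\rangle$ has a projective resolution $X$ such that $H^*(X,L)=0$ for every full local system $L$ on $E^{r+1}$ over every field of characteristic different from $p$.*

*Proof.* Put $g=(h,\sigma)$. Its fixed locus is $Z=T^h\times C_p^\sigma$, a disjoint union of axes. The eigenvalues of $g$ on the normal bundle $N$ of $Z$ are $\zeta,\zeta^{-1},\zeta$. Blow up $Z$.

If $p=2$, then $g$ acts on $N$ by a scalar. Let $Y$ be this blow-up.

If $p=3$, write $N=N_1\oplus N_2$, where $g$ acts on $N_i$ by $\zeta^i$. The ranks are $2$ and $1$. The fixed locus in the blow-up is $\mathbb P(N_1)\sqcup\mathbb P(N_2)$, where $\mathbb P$ denotes the bundle of lines.

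* At a line $\ell\subset N_1$, the normal space is $\ell\oplus\operatorname{Hom}(\ell,N_2)$, on which $g$ acts by $\zeta$.
* Along $\mathbb P(N_2)$, the normal space is $N_2\oplus\operatorname{Hom}(N_2,N_1)$, on which $g$ acts by $\zeta^2$.

Blow up both loci, and call the result $Y$.

In either case $X=Y/\langle g\rangle$ is smooth by (2.4). Every centre that was blown up is a union of axes or of $\mathbb P^1$-bundles over axes. By (2.1) and (2.3), $H^*(Y,L)=H^*(T\times C_p,L)$.

Write $L=L'\boxtimes L_{r+1}$. Using (2.2), then (b), then (2.5), we obtain
$$H^*(X,L)=\big(H^*(T,L')\otimes H^*(C_p,L_{r+1})\big)^g=H^*(T,L')\otimes H^*(C_p,L_{r+1})^\sigma=0.\qquad\square$$

## 4. The threefold for $p=3$

Write $C=C_3$. The automorphism $\gamma=(\sigma,\sigma,\sigma)$ of $C^3$ has $27$ fixed points and acts by a scalar at each. Let $Y$ be the blow-up of these points, and put
$$T_3=Y/\langle\gamma\rangle .$$
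This is a smooth threefold over $E^3$. Let $h$ be the automorphism induced by $(1,\sigma,\sigma^2)$.

**Proposition 4.1.** *The pair $(T_3,h)$ satisfies (a) and (b).*

*Proof of (a).* The fixed locus of $h$ is the image of the fixed loci in $Y$ of its three lifts,
$$(1,\sigma,\sigma^2),\qquad(\sigma,\sigma^2,1),\qquad(\sigma^2,1,\sigma).$$
In $C^3$, these lifts fix exactly the curves obtained by setting two coordinates equal to fixed points of $\sigma$.

On each exceptional $\mathbb P^2$, each lift fixes exactly the three coordinate points. These points lie on the strict transforms of the curves just described.

Thus $T_3^h$ is the union of the images of those strict transforms. Each image is a copy of $C/\sigma=E$ and is an axis. The images are disjoint, because the fixed locus of a finite-order automorphism of a smooth variety is smooth. The normal eigenvalues can be read off at a general point, and they are $\zeta,\zeta^2$.

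*Proof of (b).* We may enlarge $k$ so that it contains a primitive cube root of unity $\omega$. By (2.2) and (2.3), $H^*(T_3,L)$ is the direct sum of $H^*(C^3,L)^\gamma$ and copies of the stalks of $L$ at the $27$ points. The lift $(1,\sigma,\sigma^2)$ fixes these points, so it acts trivially on the stalks.

By (2.5), the only eigenvalues of $\sigma$ on $H^*(C,L_j)$ are $\omega$ and $\omega^2$. So $H^*(C^3,L)$ is a sum of simultaneous eigenspaces indexed by exponents $(a_1,a_2,a_3)\in\{1,2\}^3$.

Such an eigenspace is fixed by $\gamma$ exactly when $a_1+a_2+a_3\equiv0\pmod3$. This forces $a_1=a_2=a_3$. On that eigenspace $h$ acts by $\omega^{a_2+2a_3}=1$. $\square$

## 5. The threefold for $p=2$

### 5.1. A configuration of curves

Use coordinates $(t,x)$ on $\mathbb P^1\times\mathbb P^1$, and regard it as fibred over the $t$-line. Put $\Lambda=\{0,\infty,\pm1,\pm2\}$ and
$$\alpha=x\,t\,(t^2-1)(t^2-4),\qquad \beta=(x^2-t^2)(x-1)(x-2).$$
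The curves along which $\alpha$ and $\beta$ have odd order are, respectively,
$$A_0=\{x=0\}+\{x=\infty\}+\sum_{\lambda\in\Lambda}\{t=\lambda\},$$
$$B_0=\{x=t\}+\{x=-t\}+\{x=1\}+\{x=2\}.$$

The curve $B_0$ has six nodes, one over each $\lambda\in\Lambda$:
$$(0,0),\quad(\infty,\infty),\quad(\pm1,1),\quad(\pm2,2).$$
The first two are ordinary quadruple points of $A_0+B_0$. The other four are ordinary triple points.

Let $\Sigma_0$ be obtained by blowing up:

1. the twelve nodes of $A_0$, which include $(0,0)$ and $(\infty,\infty)$;
2. the four points $(\pm1,1)$ and $(\pm2,2)$;
3. the four points where the exceptional curves of step 2 meet the strict transforms of the fibres.

Let $A\subset\Sigma_0$ be the union of the strict transforms of $A_0$ and of the four exceptional curves of step 2. Let $B$ be the strict transform of $B_0$.

**Lemma 5.1.**

1. *$A$ and $B$ are the curves along which $\alpha$ and $\beta$ have odd order on $\Sigma_0$. They are smooth and meet transversally.*
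2. *$B$ consists of four disjoint sections. $A$ consists of two sections disjoint from $B$, together with rational curves in fibres, each of which meets $B$ in exactly two points.*
3. *Every set-theoretic fibre of $\Sigma_0\setminus A\to\mathbb P^1$ is a disjoint union of copies of $\mathbb C^*$. On each copy, $\sqrt\alpha$ has monodromy $-1$.*

*Proof.* The order of $\alpha$ is even on the exceptional curves of steps 1 and 3, and odd on those of step 2. The order of $\beta$ is even on all exceptional curves. The blow-ups separate all components of $A$ from one another, and likewise for $B$. No two of the curves are tangent. This proves part 1.

The sections $x=0$ and $x=\infty$ meet $B_0$ only at the quadruple points, so their strict transforms miss $B$. In each special fibre, two components of $B_0$ pass through the node of $B_0$. The strict transform of that fibre meets only the other two. An exceptional curve of step 2 meets the two components through its node. This proves part 2.

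A fibre over $t\notin\Lambda$ meets $A$ transversally at $x=0$ and $x=\infty$. The components of special fibres not contained in $A$ are the exceptional curves of steps 1 and 3. These are pairwise disjoint, and each meets $A$ transversally in exactly two points. This proves part 3. $\square$

### 5.2. A surface of general type

Choose a double cover $E\to\mathbb P^1$ whose four branch points lie outside $\Lambda$. Put $\Sigma=\Sigma_0\times_{\mathbb P^1}E$, which is a blow-up of $E\times\mathbb P^1$. We keep the names $A$ and $B$ for the pullbacks of these curves. Lemma 5.1 remains true for $\Sigma\to E$.

Let $F$ be the normalization of $\Sigma$ in $\mathbb C(\Sigma)(\sqrt\alpha,\sqrt\beta)$. By Lemma 5.1(1), $F$ is smooth. The Galois group of $F\to\Sigma$ is generated by two involutions $\tau_A$ and $\tau_B$, which change the signs of $\sqrt\alpha$ and $\sqrt\beta$ respectively.

Let $\tilde A,\tilde B\subset F$ be the reduced preimages of $A$ and $B$. The fixed loci of $\tau_A$, $\tau_B$ and $\tau_A\tau_B$ are $\tilde A$, $\tilde B$ and the nonempty finite set $\tilde A\cap\tilde B$.

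**Lemma 5.2.** *$K_F$ is nef and $K_F^2=48$.*

*Proof.* Let $\Phi$ and $\Psi$ be the classes of $\{t=\text{const}\}$ and $\{x=\text{const}\}$. Then $A_0\sim6\Phi+2\Psi$ and $B_0\sim2\Phi+4\Psi$, so
$$K_{\mathbb P^1\times\mathbb P^1}+\tfrac12(A_0+B_0)\equiv2\Phi+\Psi.$$

Consider a blow-up at a point where the branch curve has multiplicity $m$, with exceptional curve $e$. Put $\varepsilon=1$ if $e$ belongs to the new branch curve, and $\varepsilon=0$ otherwise. The class $K+\frac12(\text{branch curve})$ changes by $(1-\frac m2+\frac\varepsilon2)e$.

In our construction $(m,\varepsilon)$ is $(2,0)$ or $(3,1)$, except at the two quadruple points, where it is $(4,0)$. Let $e_0$ and $e_\infty$ be the exceptional curves at those two points. Then
$$K_{\Sigma_0}+\tfrac12(A+B)\equiv\Phi+\Delta,\qquad \Delta=\Phi+\Psi-e_0-e_\infty .$$
Here $\Delta$ is the class of the pencil $x=ct$, which has no base points on $\Sigma_0$. We have $\Phi^2=\Delta^2=0$ and $\Phi\cdot\Delta=1$.

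The map $F\to\Sigma_0$ is finite of degree $8$. It is ramified with index two over $A+B$ and over four fibres. Hence $K_F$ is numerically the pullback of the nef class $3\Phi+\Delta$, and $K_F^2=8\cdot6=48$. $\square$

**Lemma 5.3.** *Let $L_1$ be a nontrivial rank-one local system on $E$, and suppose $\operatorname{char}k\neq2$.*

1. *The subspace of $H^*(F,L_1)$ on which $\tau_A=-1$ and $\tau_B=+1$ is zero.*
2. *$\tau_B$ acts trivially on $H^*(\tilde A,L_1)$.*

*Proof.* (1) This subspace is $H_c^*(\Sigma\setminus A,\,L_1\otimes\mathcal S)$, where $\mathcal S$ is the sign local system of $\sqrt\alpha$. Let $f\colon\Sigma\setminus A\to E$ be the projection.

By Lemma 5.1(3) and (2.1), $\mathcal S$ has zero compactly supported cohomology on every fibre of $f$. Base change gives $Rf_!\mathcal S=0$. The claim follows from the projection formula.

(2) By Lemma 5.1(2), the preimage of a vertical component of $A$ is a double cover of $\mathbb P^1$ branched at two points, so it is a $\mathbb P^1$. The system $L_1$ is constant on it, and $\tau_B$ acts trivially on its cohomology.

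Over a horizontal component of $A$, the double cover $\tilde A\to A$ is pulled back from an unramified double cover of the corresponding section $\mathbb P^1\subset\Sigma_0$. It therefore consists of two copies of $E$, each mapping isomorphically to the base. These contribute nothing, by (2.1). $\square$

### 5.3. The threefold

The involution $\gamma=(\tau_A,\sigma)$ of $F\times C_2$ has fixed locus $Z=\tilde A\times C_2^\sigma$, a smooth curve. Put
$$T_2=\operatorname{Bl}_Z(F\times C_2)/\langle\gamma\rangle .$$
This is a smooth threefold over $E^2$. Let $h$ be the involution induced by $(\tau_B,\sigma)$. Its other lift is $(\tau_A\tau_B,1)$.

**Proposition 5.4.** *The pair $(T_2,h)$ satisfies (a) and (b).*

*Proof of (a).* In $F\times C_2$, the two lifts of $h$ fix the curves
$$\tilde B\times\{q\}\quad(q\in C_2^\sigma)\qquad\text{and}\qquad\{c\}\times C_2\quad(c\in\tilde A\cap\tilde B).$$
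A fixed point of either lift on the exceptional divisor must lie over one of the points $(c,q)$.

Near $(c,q)$, choose linearizing coordinates $(u,v,z)$ with $\tilde A=\{u=0\}$ and $\tilde B=\{v=0\}$, where $z$ is a coordinate on $C_2$. Then $Z=\{u=z=0\}$. Both lifts act on the exceptional line by $(u:z)\mapsto(u:-z)$.

The two fixed points on this line lie on the strict transforms of the $u$-coordinate line and the $z$-coordinate line. These are among the curves listed above.

So $T_2^h$ is the union of the images of the strict transforms of the listed curves. The images are copies of $\tilde B/\tau_A=B$ and of $C_2/\sigma=E$. All their components are axes. As before, they are disjoint because $T_2^h$ is smooth. Since $h$ is an involution, both normal eigenvalues are $-1$.

*Proof of (b).* By (2.2), (2.3) and (2.5),
$$H^*(T_2,L)=\Big(H^*(F,L_1)^{\tau_A=-1}\otimes H^*(C_2,L_2)\Big)\ \oplus\ H^{*-2}(Z,L).$$
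On the first summand, $\tau_B$ acts by $-1$ by Lemma 5.3(1), and $\sigma$ acts by $-1$ by (2.5). So $h$ acts trivially there.

The second summand is a sum of two copies of $H^{*-2}(\tilde A,L_1)$, on which $h$ acts as $\tau_B$. This action is trivial by Lemma 5.3(2). $\square$

## 6. The two fourfolds

Apply Proposition 3.1 to $T_2$ and $T_3$. We obtain smooth projective fourfolds $X_2$ over $E^3$ and $X_3$ over $E^4$.

By construction, $X_p$ is a resolution of $W_p=V_p/G_p$, where
$$V_2=F\times C_2\times C_2,\qquad G_2=\big\langle(\tau_A,\sigma,1),\ (\tau_B,\sigma,\sigma)\big\rangle\cong(\mathbb Z/2)^2,$$
$$V_3=C_3\times C_3\times C_3\times C_3,\qquad G_3=\big\langle(\sigma,\sigma,\sigma,1),\ (1,\sigma,\sigma^2,\sigma)\big\rangle\cong(\mathbb Z/3)^2.$$

**Theorem 6.1.** *Let $p\in\{2,3\}$, and put $r=p+1$.*

1. *$H^*(X_p,L)=0$ for every full $L$ on $E^r$ over every field of characteristic different from $p$.*
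2. *$X_p$ is of general type, with $\operatorname{vol}(X_2)=576$ and $\operatorname{vol}(X_3)=3456$.*
3. *The map $\pi_1(X_p)\to\pi_1(E^r)$ is an isomorphism.*

*Proof.* Part 1 follows from Propositions 3.1, 4.1 and 5.4.

(2) The three nontrivial elements of $G_2$ have fixed loci of codimensions $2$, $3$ and $3$.

An element of $G_3$ has exponent vector $(i,\,i+j,\,i+2j,\,j)$ modulo $3$. If the element is nontrivial, exactly one entry vanishes, so its fixed locus has codimension $3$.

Thus every nontrivial element of $G_p$ has order $p$ and has at least $p$ eigenvalues different from $1$ at each fixed point. In the notation of the Reid–Tai criterion, $\sum a_j\ge p\cdot\frac1p=1$. Hence $W_p$ has canonical singularities.

The map $V_p\to W_p$ is étale in codimension one, so $K_{W_p}$ pulls back to $K_{V_p}$. This class is nef; for $p=2$ we use Lemma 5.2. It follows that $\operatorname{vol}(X_p)=K_{V_p}^4/p^2$. Explicitly,
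$$\operatorname{vol}(X_2)=\frac{12\cdot48\cdot2\cdot2}{4}=576,\qquad \operatorname{vol}(X_3)=\frac{4!\cdot6^4}{9}=3456.$$

(3) By Kollár's theorem, it suffices to treat $W=W_p$. Write $G=G_p$ and $V_p=U_1\times\dots\times U_r$, with the factors displayed above.

The group $G$ has a common fixed point $o=(o_1,\dots,o_r)$. To find one, take a fixed point of $\sigma$ in each curve factor and a point of $\tilde A\cap\tilde B$ in $F$.

A quotient map by a finite group has the path-lifting property. Since $o$ is the only point over its image, every loop in $W$ based at that image lifts to a loop. So $\pi_1(V_p)\to\pi_1(W)$ is surjective. Therefore $\pi_1(W)$ is generated by the images of the groups $\pi_1(U_j)$, and these images commute with one another.

The copy of $U_j$ through $o$ is $G$-invariant. Its map to $W$ therefore factors through $U_j/G$, which is either $E$ or $\Sigma$. In both cases, $U_j/G\to E$ induces an isomorphism on $\pi_1$.

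Hence $\pi_1(W)$ is abelian, is generated by $2r$ elements, and surjects onto $\pi_1(E^r)=\mathbb Z^{2r}$. This surjection must be an isomorphism. $\square$

## 7. Proof of Theorem A

Put $X=X_2\times X_3$. It is a smooth projective eightfold of general type over $E^7$. By Theorem 6.1(3),
$$\Gamma:=\pi_1(X)=\Gamma_1\times\dots\times\Gamma_7,\qquad \Gamma_j=\pi_1(E)\cong\mathbb Z^2.$$

Let $L$ be a full local system on $E^7$ over an arbitrary field. The characteristic differs from at least one of $2$ and $3$. By Theorem 6.1(1) and the Künneth formula, $H^*(X,L)=0$. The dual of a full system is full, so
$$H_*(X,L)=0\qquad\text{for every full $L$ over every field.}\tag{7.1}$$

We prove the following more precise statement.

**Theorem 7.1.** *Let $\xi\colon\Gamma\to\mathbb Z$ be surjective and nonzero on every $\Gamma_j$. Then $\xi$ is induced by a smooth fibre bundle $X\to S^1$.*

*Proof.* Put $R=\mathbb Z[\Gamma]$, a commutative Noetherian ring. Let $\mathcal C$ be the cellular chain complex of the universal cover of $X$. It is a bounded complex of finitely generated free $R$-modules. Its total homology $H$ is therefore a finitely generated $R$-module.

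*Step 1: elements that annihilate $H$.* Choose $c_j\in\Gamma_j\setminus\{1\}$ for each $j$, and put $\delta=\prod_j(c_j-1)$.

Let $k$ be the residue field at a maximal ideal of $R[\delta^{-1}]$. The character $\Gamma\to k^*$ is nontrivial on every $c_j$, so it defines a full local system. By (7.1), $\mathcal C\otimes_Rk$ is acyclic.

Suppose that $\mathcal C[\delta^{-1}]$ is not acyclic. Its lowest nonzero homology module commutes with base change. By Nakayama's lemma, this module remains nonzero over some residue field $k$, which is a contradiction.

So $H[\delta^{-1}]=0$, and a power of $\delta$ annihilates $H$.

*Step 2: finite generation over $\mathbb Z[\ker\xi]$.* Let $I_j\subset R$ be the ideal generated by the elements $c-1$ with $c\in\Gamma_j$. The product $I_1\cdots I_7$ is generated by finitely many elements $\delta$ as in Step 1. So a power of this product annihilates $H$.

Consequently $H$ has a finite filtration in which each quotient is a finitely generated module over one of the rings
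$$R/I_j=\mathbb Z[\Gamma/\Gamma_j].$$
Since $\xi(\Gamma_j)\neq0$, the image of $\ker\xi$ in $\Gamma/\Gamma_j$ has finite index. Thus each $R/I_j$ is a finitely generated $\mathbb Z[\ker\xi]$-module, and so is $H$.

*Step 3: fibring.* The infinite cyclic cover of $X$ defined by $\xi$ has fundamental group $\ker\xi\cong\mathbb Z^{13}$. The homology of its universal cover is $H$. By Step 2 and Wall's theorem, this cover is dominated by a finite complex.

We have $\dim_{\mathbb R}X=16$ and $\operatorname{Wh}(\mathbb Z^{14})=0$. Farrell's theorem now gives the fibre bundle. $\square$

This proves Theorem A for $n=8$. For $n>8$, multiply $X$ by $n-8$ curves of genus two. $\square$

## 8. Proof of Theorem B

(1) Choose a homomorphism $\xi\colon\pi_1(X_3)=\pi_1(E)^4\to\mathbb Z$ that is surjective on each of the four factors. Let $X_3^{(m)}\to X_3$ be the connected cyclic étale cover defined by $\xi$ modulo $m$. It is a smooth projective fourfold of general type, of volume $3456\,m$.

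For a complex character $\chi$ of $\mathbb Z/m$, let $L_\chi$ be the corresponding local system on $X_3$. Then
$$H^*(X_3^{(m)},\mathbb C)=\bigoplus_\chi H^*(X_3,L_\chi).$$
If $\chi\neq1$, then $L_\chi$ is full, so its summand vanishes by Theorem 6.1(1).

Pullback is therefore an isomorphism of rational Hodge structures
$$H^*(X_3,\mathbb Q)\cong H^*(X_3^{(m)},\mathbb Q)$$
for every $m$. For $n>4$, multiply by $n-4$ fixed curves of genus two.

(2) Let $X\to S^1$ be a fibre bundle as in Theorem 7.1, with fibre $N$. Pull it back along the $m$-fold cover of $S^1$. The result $X^{(m)}$ is a connected étale cover of $X$, so it is projective and of general type, with volume $m\operatorname{vol}(X)$.

It fibres over $S^1$ with the same fibre $N$. For every field $k$, the Wang sequence gives
$$\dim_k H_i(X^{(m)},k)\le \dim_k H_i(N,k)+\dim_k H_{i-1}(N,k).$$
The right side is at most the number of simplices in a fixed triangulation of $N$. For $n>8$, again multiply by fixed curves of genus two. $\square$

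## 9. What remains open

Theorem A and the results of [HS], [PS] and [Sch] leave open whether a variety of general type of dimension $4$, $5$, $6$ or $7$ can fibre over the circle.

Our resolutions extract divisors of positive discrepancy, so the canonical classes of the examples are not nef. They therefore do not address [CKSW, Question 29], which asks whether (A) and (B) are equivalent when $K_X$ is nef.

Theorem B concerns Betti numbers. It does not decide whether the volume is bounded on a fixed smooth manifold.
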